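# Fractional Brownian fields as $H\to0$: the maximum, Pickands' constant, and all phases of the multiplicative chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximum of a normalised fractional Brownian field converges in law, after an explicit centring, as the Hurst index tends to $0$. We determine the asymptotics of Pickands' constant $\mathcal H_\alpha$ as $\alpha\to0$ up to a factor $1+o(1)$, and three terms of the expected maximum of fractional Brownian motion. We also prove that the multiplicative chaos of the field converges at every inverse temperature: subcritical, critical and supercritical.

## 1. Introduction and results

Let $B^H$ be the fractional Brownian field on $\mathbb R^d$: centred Gaussian, with $B^H(0)=0$ and $\mathbb E(B^H(x)-B^H(y))^2=|x-y|^{2H}$. Put
$$Q=[0,1]^d,\qquad \beta=\sqrt{2d},\qquad \alpha=2H,\qquad N=d/H .$$
Pickands' constant, the prefactor in the tail asymptotics of Gaussian maxima, is
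$$\mathcal H_\alpha=\lim_{T\to\infty}T^{-d}\,\mathbb E\exp\max_{x\in[0,T]^d}\big(\sqrt2B^H(x)-|x|^{\alpha}\big).$$

### Previous results

For $d=1$, the best bounds I know on the expected maximum as $H\to0$ are
$$2/\sqrt\pi-o(1)\le\sqrt H\;\mathbb E\max_{[0,1]}B^H\le1.695+o(1).$$
They are due to Bisewski [4] and to Borovkov, Mishura, Novikov and Zhitlukhin [5]. For Pickands' constant and small $\alpha$,
$$1.1527^{1/\alpha}/\Gamma(1/\alpha)\le\mathcal H_\alpha\le(21.23\,\alpha)^{1/\alpha}.$$
The lower bound is Harper's [6], and disproved the conjecture $\mathcal H_\alpha=1/\Gamma(1/\alpha)$. The upper bound is from [5] and improves on Shao [7]. Thus neither the leading constant of the maximum nor the exponential rate of $\mathcal H_\alpha$ was known.

Motivated by the passage from rough to multifractal volatility, Neuman and Rosenbaum [2] proved subcritical convergence of the chaos for $d=1$; see also [3]. Hager and Neuman [1] proved convergence in every dimension for $\gamma$ up to about $\sqrt{1.75d}$, and asked about the rest of the range $\gamma<\beta$.

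Maxima and supercritical chaos are understood for standard cut-offs of log-correlated fields [8–11]. Those results do not apply here, because $B^H$ has a strictly decreasing variance profile across scales. For branching Brownian motion with such a profile, Maillard and Zeitouni [12] found an Airy correction to the maximum. For related fields see [13, 14].

### New results

Let $-\omega=-2.3381\ldots$ be the largest zero of the Airy function, and let $\gamma_E$ be Euler's constant.

**Theorem 1.** *Let $d=1$. As $\alpha=2H\to0$,*
$$\mathcal H_\alpha\sim\frac{e^{1/2-2\gamma_E}}{2\pi\,\mathrm{Ai}'(-\omega)}\Big(\frac2\alpha\Big)^{2/3}\Big(\frac{e^3\alpha}2\Big)^{1/\alpha}e^{-\omega(2/\alpha)^{1/3}},$$
$$\mathbb E\max_{[0,1]}B^H=\sqrt{\frac2H}-\frac\omega{\sqrt2}H^{1/6}-\frac3{\sqrt2}H^{1/2}+o(H^{1/2}).$$

For the limit laws we normalise as in [1, 2]. For $x$ near $Q$, let $\rho_x$ be probability densities supported in a fixed ball, with $x\mapsto\rho_x$ Hölder continuous into $L^2$. This covers a fixed average, moving averages, and the normalisation of [2] away from the origin. Set
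$$X^H(x)=H^{-1/2}\Big(B^H(x)-\int B^H\rho_x\Big).$$
As $H\to0$ this converges in law to a Gaussian distribution $X$ with covariance $-\log|x-y|+g(x,y)$, where $g$ is continuous.

For any such field, with mollifications $X_\varepsilon$, let
$$M_\gamma=\lim_{\varepsilon\to0}e^{\gamma X_\varepsilon-\frac{\gamma^2}2\mathbb EX_\varepsilon^2}dx\qquad(\gamma<\beta).$$
The critical chaos $M_\beta$ is the same limit with an extra factor $(\frac\pi2\log\frac1\varepsilon)^{1/2}$. Put $\nu_\gamma=e^{\gamma^2g(x,x)/2}M_\gamma$ and $\nu=\nu_\beta$. Directly from the definition, if two such fields differ by a continuous field $R$, then
$$\nu_\gamma^{X+R}=e^{\gamma R}\nu^X_\gamma.\tag{1}$$

**Theorem 2.** *For every $d\ge1$ there is $c_d\in(0,\infty)$ with the following properties. Let $z_H=\beta^{-1}(2N-\omega N^{1/3}-\tfrac12)$. For every continuous $\varphi$,*
$$\mathbb P(X^H\le z_H+\varphi\text{ on }Q)\to\mathbb E\exp\Big(-c_d\int_Qe^{-\beta\varphi}d\nu\Big).\tag{2}$$
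*The variable $\max_QX^H-z_H$ converges in law, with convergence of means, to $\beta^{-1}(\mathcal G+\log(c_d\nu(Q)))$, where $\mathcal G$ is an independent standard Gumbel variable. The law of the maximiser converges to $\mathbb E[\nu(\cdot)/\nu(Q)]$. Moreover,*
$$\mathcal H_\alpha\sim\frac{c_d}{\beta\sqrt e\,\mathrm{Ai}'(-\omega)}\,N^{2/3}\Big(\frac{e^3}N\Big)^{N/2}e^{-\omega N^{1/3}},\qquad c_1=\frac{e^{1-2\gamma_E}}{\pi\sqrt2}.\tag{3}$$

**Theorem 3.** *The following limits hold in law, for the weak topology of measures on $Q$, jointly with $X^H\to X$.*

1. *If $0<\gamma<\beta$, then $e^{\gamma X^H-\frac{\gamma^2}2\mathbb E(X^H)^2}dx\to M_\gamma$.*
2. *If $\gamma\ge\beta$, there are constants $a_H$ such that $a_H^{-1}e^{\gamma X^H}dx\to\mu_\gamma$, where for continuous $f\ge0$*
$$\mathbb E\big[e^{-\int f\,d\mu_\gamma}\,\big|\,X\big]=\exp\Big(-\int_Qf^{\beta/\gamma}d\nu\Big).$$
*The constants satisfy $H\log a_H\to\tau(\gamma):=\frac d2+\beta(\gamma-\beta)-d\log(\gamma/\beta)$.*

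*For $\gamma\le\beta$ the convergence is in probability under any coupling in which $X^H\to X$ in probability.*

Thus $\mu_\beta=\nu$. For $\gamma>\beta$ the limit is purely atomic, and its normalised weights are Poisson–Dirichlet with parameter $\beta/\gamma$. Part 1, which is the easy part, answers the question of [1] for the fields $X^H$.

Two constants are not computed in closed form. For $d\ge2$, $c_d$ is characterised by (19). The constant $a_H$ is defined in §7 and is evaluated only on the exponential scale.

**Method.** By self-similarity, the tail of the maximum nearly solves Hermite's equation, uniformly from the bulk to infinity. Pickands' constant is its amplitude at infinity. A nonlinear matching with critical chaos forces the bulk to sit at the largest zero of the Hermite function, and it also fixes the amplitude.

## 2. Scale decomposition and cited facts

Fix a smooth radial $\chi\ge0$ supported in $B(0,\frac12)$ with $\int\chi^2=1$, and let $k=\chi*\chi$. Let $\xi$ be white noise on $\mathbb R\times\mathbb R^d$, and let $\mathcal F_t$ be generated by $\xi$ on $(-\infty,t]\times\mathbb R^d$. Define
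$$dY_s(x)=\int e^{sd/2}\chi(e^s(x-y))\,\xi(ds,dy),\qquad Y_t=\int_0^tdY_s,$$
$$Z_t=\int_0^te^{-Hs}dY_s=e^{-Ht}Y_t+H\int_0^te^{-Hs}Y_s\,ds.\tag{4}$$
For fixed $t$, $Z_t\to Y_t$ locally in $C^1$ as $H\to0$.

The field $Z=Z_\infty$ is continuous and stationary, with variance $1/(2H)$. Its restrictions to sets at distance at least $1$ are independent. Also
$$Z(x)=Z_t(x)+e^{-Ht}Z'(e^tx),\tag{5}$$
where $Z'$ is a copy of $Z$ independent of $\mathcal F_t$.

Each derivative of positive order of $Z_t(e^{-t}\cdot)$ has variance bounded uniformly in $t,H\ge0$. Hence, on any cube $I$ of side $O(e^{-t})$,
$$\mathbb P\big(e^{-t}\max_I|\nabla Z_t|>r\big)\le Ce^{-cr^2},\tag{6}$$
and the same holds for $Y_t$.

Put
$$b=\int_0^1\frac{1-k(r)}r\,dr,\qquad\kappa=2H\int_0^\infty\frac{1-k(r)}{r^{1+2H}}\,dr=1+2Hb+O(H^2).$$
Note that $\kappa\ge1$. The correlation function of $Z$ is $1-\kappa|x|^{2H}+O(|x|^2)$. The field $Y=Y_\infty$ is log-correlated, with $g(x,x)=-b$.

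Let $G^H(x)=\int_{-\infty}^0e^{-Hs}(dY_s(x)-dY_s(0))$. Computing increments shows that $\sqrt{H/\kappa}\,(Z-Z(0)+G^H)$ is a fractional Brownian field. We may therefore take
$$X^H=\kappa^{-1/2}(Z+R^H),\qquad R^H(x)=G^H(x)-\int(Z+G^H)\rho_x.\tag{7}$$
The covariance of $Z$ lies between $0$ and $\log_+(1/|x|)$. So $R^H(x)$ converges in $L^2$ as $H\to0$, and
$$\mathbb E|R^H(x)-R^H(y)|^2\le C\big(|x-y|^2+\|\rho_x-\rho_y\|_2^2\big).$$
By Kolmogorov's criterion, $\mathbb E\max_Q|R^H-R|^2\to0$ for a continuous field $R$, and $X=Y+R$.

Besides standard Gaussian inequalities, we use the following facts.

**(F1)** [15, 16] Let $M'$ be the critical chaos of $Y$. It is locally finite, has full support and no atoms, and almost surely does not charge a given Lebesgue-null set. For a cube $A$ and continuous $f$, in probability,
$$\int_Ae^{\beta Y_t-td}dx\to0,\qquad\int_Af\,(\beta t-Y_t)e^{\beta Y_t-td}dx\to\int_Af\,dM'.$$

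**(F2)** [8] $t^{-1}\mathbb E\max_QY_t\to\beta$. By (4), it follows that $\mathbb E\max_QZ\le C/H$.

**(F3)** (Pickands' theorem for fields [18].) For fixed $H$, as $x\to\infty$,
$$\mathbb P\big(\sqrt{2H}\max_QZ>x\big)\sim Kx^{N-1}e^{-x^2/2},\qquad K=(2\pi)^{-1/2}\kappa^{N/2}\mathcal H_\alpha.$$

**(F4)** [21] The parabolic cylinder function $D=D_{N-1}$ solves $D''=(x^2/4+\frac12-N)D$, with $D(x)\sim x^{N-1}e^{-x^2/4}$ as $x\to\infty$. As $N\to\infty$, its largest zero $\zeta$ satisfies
$$\zeta=2(N-\tfrac12)^{1/2}-\omega N^{-1/6}+O(N^{-5/6}),\qquad D'(\zeta)\sim(2\pi)^{1/4}\Gamma(N)^{1/2}N^{1/12}\mathrm{Ai}'(-\omega).$$

**(F5)** For the covariance $-\log|e^{ix}-e^{iy}|$ on $\mathbb T=\mathbb R/2\pi\mathbb Z$, the mass $\nu(\mathbb T)$ has the law of $\pi\sqrt2/\mathcal E$, with $\mathcal E$ standard exponential. For the covariance $-\log|x-y|$ on $[0,1]$ and $s<1$,
$$\mathbb E\big(\sqrt2\,\nu([0,1])\big)^s=\frac{\mathsf G(4-2s)}{\mathsf G(1-s)\,\mathsf G(2-s)^2\,\mathsf G(4-s)},$$
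where $\mathsf G$ is Barnes' function. These are the formulas of Remy [19] and Remy–Zhu [20], taken to the critical point by $M_\gamma/(\beta-\gamma)\to2M_\beta$ [17, Theorem 3.1]. They are used only in §6.

## 3. Uniform tail estimates

### Treating all temperatures as maxima

Let $F(\gamma)=\mathbb E\log\int_Qe^{\gamma Z}$, and set
$$m_\gamma=(F(\gamma)+\gamma_E)/\gamma,\qquad m_\infty=\mathbb E\max_QZ,\qquad V_\infty=Z-m_\infty.$$
For $\gamma<\infty$, take an independent Poisson process $(x_i,\eta_i)$ with intensity $dx\,e^{-\eta}d\eta$. Put $V_\gamma(x_i)=Z(x_i)+\eta_i/\gamma-m_\gamma$, and $V_\gamma=-\infty$ elsewhere. Then
$$\mathbb P(V_\gamma\le\varphi\text{ on }A\mid\xi)=\exp\Big(-\int_Ae^{\gamma(Z-m_\gamma-\varphi)}dx\Big).\tag{8}$$
Let $S_\gamma=\max_QV_\gamma$ and $p_\gamma(u)=\mathbb P(S_\gamma>u)$. For finite $\gamma$, $S_\gamma$ has the law of $\gamma^{-1}(\log\int_Qe^{\gamma Z}+\mathcal G)-m_\gamma$. In all cases $\mathbb ES_\gamma=0$.

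Write $\gamma_t=\gamma e^{-Ht}$. The points $(e^tx_i,\eta_i+td)$ form a Poisson process with the same intensity. So (5) gives
$$V_\gamma(x)=Z_t(x)+e^{-Ht}\big(V'(e^tx)-\delta_t\big),\qquad\delta_t=e^{Ht}(m_\gamma+td/\gamma)-m_{\gamma_t},\tag{9}$$
where $V'$ is a copy of $V_{\gamma_t}$ independent of $\mathcal F_t$. Equivalently,
$$V_\gamma(x)>\varphi(x)\iff V'(e^tx)>\varphi_t(x):=e^{Ht}(\varphi(x)-Z_t(x))+\delta_t.$$
For $\varphi\equiv u$ we write $u_t(x)$ for $\varphi_t(x)$. Evaluating at the maximiser of $V'$ on $Q$, which is independent of the stationary field $Z_t$, gives
$$p_\gamma(u)\ge\mathbb E\,p_{\gamma_t}(u_t(0)).\tag{10}$$

The function $F$ is convex, with $F(0)=0$ and $0\le F'\le m_\infty\le C/H$. So, for $\gamma$ bounded below, $m_\gamma$ and $\gamma\,\partial_\gamma m_\gamma=F'-m_\gamma$ are $O(1/H)$. Therefore
$$|\delta_t|\le Cte^{Ht}\quad\text{if }t\le1/H\text{ or }\gamma=\infty.\tag{11}$$

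**Conventions.** In this section $H$ is small, and constants are uniform in $H$ and in $\gamma\in[\gamma_{\min},\infty]$, for any fixed $\gamma_{\min}>0$. "Large $u$" means all $u\ge C$ if $\gamma=\infty$. If $\gamma<\infty$, it means $C\le u\le\bar u(H)$ for some $\bar u(H)\to\infty$. Constants and thresholds may depend on the exponent $n$ in each statement. We write $\Psi$ for the standard Gaussian tail.

**Lemma 1.** *The variables $S_\gamma$ are uniformly integrable, and*
$$e^{-C(u+Hu^2)}\le p_\gamma(u)\le Ce^{-cu}\qquad(u\ge1).$$
*For all $u\ge C$, $\log p_\gamma$ has slope at most $Cu$ in absolute value, and $p_\gamma(u-1)^2\le Cp_\gamma(u)^{3/2}$.*

*Proof.* For the upper bound we use the idea of Dekking and Host [23]. Let $e^t=2j$, with $j$ an integer and $t\le1/H$. Apply (9) at parameter $\gamma e^{Ht}$. The cube $e^tQ$ contains $j$ unit cubes at mutual distance at least $1$. Evaluate (9) at the maximiser of $V'$ on their union and take expectations. For independent copies $S^{(i)}$ of $S_\gamma$, this gives
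$$\mathbb E\max_{i\le j}S^{(i)}\le C\log2j.$$
Taking $j=2$ gives $\mathbb E|S_\gamma|\le\mathbb E|S^{(1)}-S^{(2)}|\le C$. Hence $\mathbb E(\max_{i\le j}S^{(i)})_+\le C\log2j$. Markov's inequality gives $(1-p_\gamma(2C\log2j))^j\ge\frac12$. This proves the upper bound for $u\le1/H$. For $u\ge1/H$, Gaussian concentration gives $p_\gamma(u)\le e^{-Hu^2/4}+e^{-\gamma u/2}$, which suffices.

For the lower bound use (10) with $t=\min(u,1/H)$. Since $p_{\gamma_t}(-C)\ge\frac12$, we get $p_\gamma(u)\ge\frac12\mathbb P(Z_t(0)\ge Cu)$. Now use $\operatorname{Var}Z_t(0)\ge e^{-2}t$.

Write $p_\gamma=\Psi\circ\theta$. By Ehrhard's inequality [22], $u\mapsto\Psi^{-1}(\mathbb P(S>u))$ is concave whenever $S$ is a convex function of a Gaussian vector. This applies directly to $S_\infty$. Applied to maxima of independent normals, it shows in the limit that $\mathcal G$ is a convex function of a standard normal. So $\theta$ is concave for finite $\gamma$ too.

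By the tail bounds, there are constants $v_1<v_2$ with $0\le\theta(v_1)$ and $\theta(v_1)+1\le\theta(v_2)\le C$. Concavity gives a uniform Gaussian left tail for $S_\gamma$, and hence uniform integrability. It also gives $\theta'(u)\le C$ and $\theta(u-1)\ge0.9\,\theta(u)$ for $u\ge C$. The last two claims follow from $\Psi(x)\asymp(1+x)^{-1}e^{-x^2/2}$ for $x\geq0$. ∎

**Lemma 2.** *Fix $n$ and a ball $B$. For large $u$,*
$$\mathbb P\big(\exists x,y\in B:\ |x-y|\ge u^{-n},\ V_\gamma(x)>u,\ V_\gamma(y)>u\big)\le u^{-n}p_\gamma(u).$$

*Proof.* Use (9) with $e^t=u^{n+1}$, and write $\tilde p=p_{\gamma_t}$ and $U=u_t(0)$. Cover $e^tB$ by at most $u^C$ unit cubes. The points $e^tx$ and $e^ty$ lie in cubes at distance at least $1$. So, given $\mathcal F_t$, the event has probability at most $u^C\tilde p(\min_Bu_t)^2$.

By (6), $|\nabla Z_t|\le e^tu^2$ on $B$, outside an event of probability $u^Ce^{-cu^4}$. This probability is negligible because $p_\gamma(u)\ge e^{-Cu^2}$. When the gradient bound holds, $\min_Bu_t$ is within $1$ of the minimum over a fixed grid of $u^C$ points. By stationarity and (10), it is enough to show that
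$$\mathbb E\tilde p(U-1)^2\big/\mathbb E\tilde p(U)$$
decays faster than any power of $u$.

Let $L=\log^2u$. Lemma 1 gives
$$\mathbb E\tilde p(U-1)^2\le Ce^{-cL}\,\mathbb E\tilde p(U)+\mathbb P(U\le L),\qquad\mathbb P(U\le L+1)\le e^{CL^2}\,\mathbb E\tilde p(U).$$
By (11), $U$ is Gaussian with mean $e^{Ht}(u+O(t))$ and standard deviation at most $e^{Ht}\sqrt t$. For small $H$ we have $e^{Ht}\le\sqrt u$. The inequality $\Psi(x+\varepsilon)\le e^{-x\varepsilon}\Psi(x)$ therefore gives
$$\mathbb P(U\le L)\le e^{-\sqrt u/(2t)}\,\mathbb P(U\le L+1).$$
So the ratio is at most $Ce^{-c\log^2u}+e^{C\log^4u-c\sqrt u/\log u}$. ∎

**Lemma 3.** *Let $A$ be a closed cube, or a union of two touching closed cubes, with sides in $[1,10]$. Suppose that $u=\min_A\varphi$ is large and $\operatorname{Lip}\varphi\le u$. For every $n$,*
$$\mathbb P(V_\gamma>\varphi\text{ somewhere on }A)=(1+O(u^{-n}))\int_Ap_\gamma(\varphi(x))\,dx.$$

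*Proof.* Drop the index $\gamma$ and call the event $E$. Extend $\varphi$ to $\mathbb R^d$ with the same minimum and Lipschitz constant, and assume $0\in A$. Let $r=21\sqrt d$. Call $x$ a *peak* if it is the unique maximiser of $V$ on $\bar B(x,r)$.

By stationarity, peaks of height above $v$ have a constant spatial intensity $q(v)$. The set $A$ contains at most one peak, so
$$\mathbb P(E)\ge\int_Aq(\varphi).$$
In particular $q\le p$.

Let $j=n+2d+2$ and $\ell=u^{-j}$. Suppose $V(x)>\varphi(x)$ for some $x\in A$, and that the event of Lemma 2, with exponent $j$ and $B=\bar B(0,3r)$, does not occur. The maximiser of $V$ on $B$ is almost surely unique (for $\gamma=\infty$ see [26, Lemma 2.6]). It lies within $\ell$ of $x$, so it is a peak. With $A^\ell$ the $\ell$-neighbourhood of $A$, we obtain
$$\mathbb P(E)\le\int_{A^\ell}q\big(\max(\varphi-\ell u,u)\big)+\ell p(u).$$
For $A=Q$ and constant $\varphi$, this shows that $q(u)=(1+O(u^{-j}))p(u)$.

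In general $u\le\varphi\le Cu$ on $A$. The two bounds and the slope estimate in Lemma 1 give
$$\mathbb P(E)=(1+O(\ell u^2))\int_Ap(\varphi)+O(\ell p(u)).$$
Finally, $p(\varphi)\ge cp(u)$ within distance $u^{-2}$ of a minimiser of $\varphi$. So $\int_Ap(\varphi)\ge cu^{-2d}p(u)$, which absorbs the last error. ∎

**Lemma 4.** *For every $n$, all $t\in[1,2]$ and large $u$,*
$$p_\gamma(u)=(1+O(u^{-n}))\,e^{td}\,\mathbb E\,p_{\gamma_t}(u_t(0)).$$

*Proof.* On the event $\max_Q(|Z_t|+|\nabla Z_t|)\le u/4$, apply Lemma 3 conditionally to $V'$ on $e^tQ$. It gives
$$\mathbb P(S_\gamma>u\mid\mathcal F_t)=(1+O(u^{-n}))\,e^{td}\int_Qp_{\gamma_t}(u_t(x))\,dx.$$
The complementary event has probability at most $Ce^{-cu^2}$. For small $H$ this is $O(u^{-n}p_\gamma(u))$, by Lemma 1. Take expectations and use stationarity. ∎

## 4. From tails to limit laws

We condition on the coarse scales, as Lalley and Sellke [27] did for branching Brownian motion.

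**Lemma 5.** *Consider a sequence $H\to0$, with $\gamma=\gamma(H)\in[1,\infty]$. Suppose that $\delta_t\to st$ for every $t\in\mathbb N$, where $s\ge\beta$. Let $A$ be a cube with side in $[1,10]$.*

*(a) For Lipschitz $\varphi$, put $\Lambda_t=e^{td}\int_Ap_{\gamma_t}(\varphi_t(x))dx$. Then*
$$\lim_{t\to\infty}\limsup_{H\to0}\mathbb E\big|\mathbb P(V_\gamma\le\varphi\text{ on }A\mid\mathcal F_t)-e^{-\Lambda_t}\big|=0.$$

*(b) Suppose also that $s=\beta$ and that, for some $c_*\ge0$,*
$$\limsup_{H\to0}|e^{\beta u}p_{\gamma_t}(u)-c_*u|\le C\qquad(t\in\mathbb N,\ u\ge C).\tag{12}$$
*Let $\Xi$ be bounded and $\xi$-measurable. Let $\varphi^H,\varphi$ be $\xi$-measurable continuous functions with $\varphi^H\to\varphi$ uniformly in probability. Then*
$$\mathbb E[\Xi;\,V_\gamma\le\varphi^H\text{ on }A]\to\mathbb E\Big[\Xi\exp\Big(-c_*\int_Ae^{-\beta\varphi}dM'\Big)\Big].\tag{13}$$

*Proof.* (a) Tile $A$ by congruent cubes $I$ with side in $[e^{-t},2e^{-t}]$. Let $I^*$ be the concentric cube with three times the side. We claim that for each $L$, with probability tending to $1$ as $t\to\infty$,
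$$\min_{I^*}(\beta t-Y_t)\ge L+e^{-t}\max_{I^*}|\nabla Y_t|\quad\text{for all }I.\tag{14}$$

Let $y$ be the value of $Y_t$ at the centre of $I$. Gaussian regression on $y$ and (6) give $e^{-t}\max_{I^*}|\nabla Y_t|\le C|y|/t+\Delta$, where $\Delta$ is independent of $y$ and has a uniform Gaussian tail. If $|y|\le2\beta t$, failure of (14) at $I$ forces $y\ge\beta t-L-C-C\Delta$. Exponential tilting gives
$$\mathbb P(y\ge\beta t-r)\le t^{-1/2}e^{-td+\beta r}.$$
So failure at $I$ has probability at most $C_Lt^{-1/2}e^{-td}+2e^{-4td}$. There are $O(e^{td})$ cubes, which proves the claim.

Take $L$ large, fix $t$, and condition on $\mathcal F_t$ on the event (14). As $H\to0$, $\varphi_t\to\varphi+st-Y_t$ in Lipschitz norm. For small $H$, Lemma 3 therefore applies to $V'$, with $u\ge L/2$, on each $e^tI$ and on each union of two touching such cubes.

Let $E_I=\{V_\gamma>\varphi\text{ somewhere on }I\}$, and let $\pi_I$ be its conditional probability. Then $\lambda:=\sum_I\pi_I=(1+O(1/L))\Lambda_t$ and $\max_I\pi_I=O(1/L)$. For distinct touching cubes, inclusion–exclusion gives
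$$\mathbb P(E_I\cap E_J\mid\mathcal F_t)=O(1/L)(\pi_I+\pi_J).$$
Also, $E_I$ is conditionally independent of the family of all $E_J$ with $J$ not touching $I$.

The Chen–Stein bound [24, Theorem 1] says that the probability that no $E_I$ occurs differs from $e^{-\lambda}$ by at most
$$\lambda^{-1}\sum_{I\cap J\ne\emptyset}\big(\pi_I\pi_J+1_{I\ne J}\,\mathbb P(E_I\cap E_J\mid\mathcal F_t)\big)=O(1/L).$$
Since also $|e^{-\lambda}-e^{-\Lambda_t}|=O(1/L)$, part (a) follows.

(b) First let $\varphi^H=\varphi$ be deterministic and Lipschitz. On the event (14), condition (12) and the monotonicity of $p_{\gamma_t}$ show that the upper and lower limits of $\Lambda_t$ as $H\to0$ have the form
$$\int_A\big(c_*(\beta t-Y_t)+O(1)\big)e^{-\beta\varphi}e^{\beta Y_t-td}dx.$$
By (F1), this tends to $c_*\int_Ae^{-\beta\varphi}dM'$. Approximating $\Xi$ by $\mathbb E[\Xi\mid\mathcal F_t]$ and using (a) proves (13).

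Since $\Xi$ is arbitrary, (13) extends to random Lipschitz functions taking finitely many values. The general case follows by uniform approximation and monotonicity in $\varphi$. ∎

## 5. The maximum and Pickands' constant

In this section $\gamma=\infty$. Write $m=m_\infty$ and $T(v)=\mathbb P(\max_QZ>v)=p_\infty(v-m)$.

### Step 1. A uniform version of Pickands' theorem

The semigroup $P_tf(v)=e^{td}\,\mathbb Ef(e^{Ht}(v-Z_t(0)))$ has generator $\mathcal L=\frac12\partial_v^2+Hv\partial_v+d$. Lemma 4 says that
$$P_tT=\big(1+O((v-m)^{-4})\big)T\qquad(t\in[1,2],\ v\ge m+C).$$
The function $w=\int_1^2P_tT\,dt$ is smooth and positive, and $\mathcal Lw=P_2T-P_1T$. Hence $w=(1+O((v-m)^{-4}))T$ and $\mathcal Lw=O((v-m)^{-4})w$.

Put $\psi=e^{Hv^2/2}w$. For $v\ge m+C$,
$$\psi''=(W+\varepsilon)\psi,\qquad W(v)=H^2v^2+H-2d,\qquad|\varepsilon(v)|\le C(v-m)^{-4}.$$
The function $\psi_0(v)=D(\sqrt{2H}v)$ solves $\psi_0''=W\psi_0$. By (F4), its largest zero is $z=\zeta/\sqrt{2H}=z_H+o(1)$. In particular $Hz\to\beta$, so $W(z+u)\to0$ and
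$$\psi_0(z+u)/\psi_0'(z)\to u\quad\text{locally uniformly}.\tag{15}$$

On $(z,\infty)$, $\psi_0$ is concave up to the zero of $W$. Beyond that point it is convex and tends to $0$, so it decreases. Therefore $\psi_0(v)/(v-z)$ is decreasing on $(z,\infty)$.

Let $r=\psi/\psi_0$. By (F3), $r(\infty)=K$. We have $(\psi_0^2r')'=\varepsilon\psi_0^2r$, which is integrable at infinity. So $\psi_0^2r'$ has a limit, and this limit is $0$ because $r$ is bounded near infinity. Integrating from infinity gives, for $v>z$ and $v\ge m+C$,
$$|r'(v)|\le C\sup_{[v,\infty)}r\cdot\int_v^\infty(y-m)^{-4}\Big(\frac{y-z}{v-z}\Big)^2dy.\tag{16}$$
Let $a=\max(m,z)$. The integral is at most $(v-a)^{-3}$. A second integration gives $\sup_{[v,\infty)}|r-K|\le C(v-a)^{-2}\sup_{[v,\infty)}r$. With $h(v)=e^{-Hv^2/2}\psi_0(v)$, we conclude that, uniformly in small $H$,
$$T(v)=Kh(v)\big(1+O((v-a)^{-2})\big)\qquad(v\ge a+C).\tag{17}$$

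### Step 2. The difference $m-z$ is bounded

Suppose $z-m\to\infty$ along a sequence. The integral in (16) is at most $(z-m)^{-1}(v-z)^{-2}$, so $r/K\to1$ uniformly on $[z+1,\infty)$. Let $\tilde\psi(u)=\psi(z+u)/(K\psi_0'(z))$. By (15), $\tilde\psi(1)\to1$ and $\tilde\psi(2)\to2$. Also $\tilde\psi''=o(1)\tilde\psi$ on $[-1,2]$. Hence $\tilde\psi(-1)\to-1$, which contradicts $\psi>0$.

Suppose instead that $m-z\to\infty$. Pass to a subsequence with $Hm\to s\in[\beta,\infty)$, so that $\delta_t=(e^{Ht}-1)m\to st$. Fix a large $v_0$. For $u\ge v_0$, (17) and the monotonicity of $\psi_0(v)/(v-z)$ give
$$p_\infty(u)\le3\,\frac{h(m+u)}{h(m+v_0)}\le3e^{-Hm(u-v_0)}\,\frac{m+u-z}{m+v_0-z}.$$
So $\limsup_Hp_\infty(u)\le Ce^{-\beta u}$ for every real $u$. Apply Lemma 5(a) with $A=Q$ and $\varphi\equiv1$. We have
$$\limsup_{H\to0}\Lambda_t\le C\int_Qe^{\beta Y_t-td}dx,$$
which tends to $0$ by (F1). Thus $p_\infty(1)\to0$, which contradicts Lemma 1.

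### Step 3. The amplitude converges

By Step 2, (15), (17) and Lemma 1, $Kh'(z)$ stays bounded away from $0$ and $\infty$. Take a subsequence along which $Kh'(z)\to c_*$ and $m-z$ converges. Then $\delta_t\to\beta t$. Since $h(z+u)/h'(z)\to ue^{-\beta u}$, all limit points of $T(z+u)$ have the form $c_*ue^{-\beta u}(1+O(u^{-2}))$.

Lemma 5(b), after the shift by $m-z$, now shows that (13) holds with $Z-z$ in place of $V_\gamma$. We may also pass to the limit in Lemma 3. Comparing the two results gives
$$1-\mathbb E\exp\Big(-c_*\int_Ae^{-\beta\varphi}dM'\Big)=c_*\big(1+O(u^{-2})\big)\int_A\varphi e^{-\beta\varphi}dx.\tag{18}$$
This holds for cubes $A$ with side in $[1,10]$ and deterministic $\varphi\ge u\ge C$ with $\operatorname{Lip}\varphi\le u/2$.

Take $A=Q$, $\varphi\equiv u$ and $\sigma=c_*e^{-\beta u}$. Letting $u\to\infty$ gives
$$\log c_*=\lim_{\sigma\downarrow0}\Big(\frac\beta\sigma\big(1-\mathbb Ee^{-\sigma M'(Q)}\big)+\log\sigma\Big).\qquad\text{Define }c_d=c_*e^{-bd}.\tag{19}$$
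The limit in (19) does not depend on the subsequence. Hence $Kh'(z)\to c_*$, and (13) holds for $Z-z$, as $H\to0$ without passing to subsequences.

### Step 4. Proof of Theorem 2, apart from the value of $c_1$

Since $\kappa^{N/2}\to e^{bd}$, the limit $Kh'(z)\to c_*$ reads
$$\mathcal H_\alpha\,(2\pi)^{-1/2}\sqrt{2H}\,e^{-\zeta^2/4}D'(\zeta)\to c_d.$$
In particular $c_d$ does not depend on $\chi$. By (F4), $\zeta^2/4=N-\frac12-\omega N^{1/3}+o(1)$. Stirling's formula and $\sqrt{2H}=\beta N^{-1/2}$ now give the asymptotic formula in (3).

By (7), $X^H\le z_H+\varphi$ is equivalent to $Z-z\le\varphi^H$, where
$$\varphi^H=\kappa^{1/2}(z_H+\varphi)-z-R^H\to\varphi+\beta b-R.$$
By (1), $e^{\beta R}M'=e^{bd}\nu$. Hence $c_*e^{-\beta^2b}e^{\beta R}M'=c_d\nu$, and (13) gives (2).

Constant $\varphi$ gives the limit law of the maximum. The means converge by Lemma 1, Step 2 and the $L^2$ bound on $\max_Q|R^H|$.

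Finally, let $A\subset Q$ be a cube. Since $\nu(\partial A)=0$, monotone approximation extends (2) to functions that are constant on $A$ and on $Q\setminus A$. In the limit, the two centred maxima are conditionally independent shifted Gumbel variables. The one over $A$ is the larger with conditional probability $\nu(A)/\nu(Q)$. This gives the law of the maximiser. ∎

## 6. The constants in dimension one

Let $d=1$, so that $\beta=\sqrt2$.

**The value of $c_1$.** Let $Y^\circ$ be the field on $\mathbb T$ whose covariance is the periodisation of that of $Y$. On arcs of length at most $3$ it has the law of $Y$, and it has dependence range $1$.

Cut $\mathbb T$ into six equal arcs $A_i$, and put $e_i=1-\exp(-c_*\int_{A_i}e^{-\beta\varphi}dM')$, where $M'$ is now the critical chaos of $Y^\circ$. Formula (18) applies to each arc and to each union of two adjacent arcs. For $i\ne j$ it gives
$$\mathbb Ee_ie_j=O(u^{-2})\int_{\mathbb T}\varphi e^{-\beta\varphi},$$
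by inclusion–exclusion for adjacent arcs and by independence otherwise. Bonferroni's inequalities then give (18) for $A=\mathbb T$.

For $j\ne0$, the $j$th Fourier coefficient of the covariance of $Y^\circ$ is $(2\pi|j|)^{-1}\int_0^{|j|}\hat k$. Here $\hat k\ge0$ is rapidly decreasing and $\int_0^\infty\hat k=\pi$. The circle field $X^\circ$ of (F5) has coefficients $1/(2|j|)$. So we can write
$$Y^\circ+G=X^\circ+\mathcal N,$$
where $G$ is a smooth stationary Gaussian field independent of $Y^\circ$, and $\mathcal N$ is a Gaussian constant independent of $X^\circ$. Comparing covariances on the diagonal gives $v:=\operatorname{Var}G(0)=\operatorname{Var}\mathcal N+b$. By (1) and (F5),
$$\int_{\mathbb T}e^{\beta G}dM'\overset{\rm law}=\lambda e^{b+\beta\mathcal N}/\mathcal E,\qquad\lambda=\pi\sqrt2.$$

Apply (18) on $\mathbb T$ with $\varphi=u-G$, and average over $G$. The event $\|G\|_{C^1}>u/4$ has probability $O(e^{-cu^2})$ and is negligible. The right side becomes
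$$2\pi c_*\,\mathbb E\big[(u-G(0))e^{-\beta(u-G(0))}\big]+o(e^{-\beta u})=\lambda c_*e^{v-\beta u}\big(\beta u-2v+o(1)\big).$$
For the left side use the Bessel function expansion, valid for all $s>0$,
$$1-\mathbb Ee^{-s/\mathcal E}=1-2\sqrt sK_1(2\sqrt s)=s\big(\log(1/s)+1-2\gamma_E\big)+O(s^{3/2}).$$
Take $s=\lambda c_*e^{b+\beta\mathcal N-\beta u}$ and average over $\mathcal N$. The left side becomes
$$\lambda c_*e^{v-\beta u}\big(\beta u-2v+b-\log(\lambda c_*)+1-2\gamma_E+o(1)\big).$$
Hence $c_1=c_*e^{-b}=e^{1-2\gamma_E}/\lambda$. This completes Theorem 2 and gives the first formula of Theorem 1.

**The expected maximum.** Take $\rho_x=1_{[0,1]}$. Then $\mathbb E\max B^H=\sqrt H\,\mathbb E\max X^H$, and $X$ is the interval field of (F5) minus its average. By (1), subtracting the average does not change $\mathbb E\log\nu(Q)$.

Differentiate the moment formula in (F5) at $s=0$, using
$$\mathsf G'(x)/\mathsf G(x)=(x-1)\Gamma'(x)/\Gamma(x)-x+\tfrac12(1+\log2\pi).$$
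This gives $\mathbb E\log(\sqrt2\,\nu(Q))=\gamma_E+\log2\pi-\frac72$. Therefore $\gamma_E+\mathbb E\log(c_1\nu(Q))=-\frac52$. By Theorem 2,
$$\mathbb E\max_QX^H=z_H-\frac5{2\sqrt2}+o(1)=\frac1{\sqrt2}\Big(\frac2H-\omega H^{-1/3}-3\Big)+o(1).$$
This proves Theorem 1. ∎

## 7. Proof of Theorem 3

By (7), $\gamma X^H=\tilde\gamma(Z+R^H)$, where $\tilde\gamma=\gamma\kappa^{-1/2}$. We use only that $\tilde\gamma\le\gamma$ and $\tilde\gamma\to\gamma$. So the proof also covers the factor $\Gamma(H)^{1/2}$ used in [1] in place of $H^{-1/2}$.

### Step 1. The subcritical phase

Let $\gamma<\beta$, let $1<q<2d/\gamma^2$, and let $f\ge0$ be continuous. Put $J_H=\int_Qfe^{\tilde\gamma Z-\tilde\gamma^2/(4H)}dx$ and $J=\int_Qf\,dM^Y_\gamma$. The covariance of $\tilde\gamma Z$ is at most that of $\gamma Y$. Kahane's convexity inequality and moment bound [25] give $\|J_H\|_q\le\|J\|_q<\infty$.

For each $t$, $\mathbb E[J_H\mid\mathcal F_t]\to\mathbb E[J\mid\mathcal F_t]$. Thus $J_H\to J$ weakly in $L^q$. The norm bound and uniform convexity make the convergence strong. Since $R^H\to R$ and $\mathbb E(Z+R^H)^2-1/(2H)\to g(x,x)+b$ uniformly, part 1 follows from (1).

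### Step 2. The free energy

Extend $\tau$ by $\tau(\gamma)=\gamma^2/4$ for $\gamma\le\beta$; the result is $C^1$. We claim that $HF\to\tau$. This is the value suggested by the continuous random energy model [28]. The functions $HF$ are convex and uniformly Lipschitz. Let $\bar\tau$ be a subsequential limit.

For $\gamma<\beta$, Step 1 and the tightness of $S_\gamma$ give $F(\gamma)=\gamma^2/(4H)+O(1)$. So $\bar\tau=\tau$ on $[0,\beta]$.

For a lower bound when $\gamma>\beta$, let $e^t$ be an integer and tile $Q$ by cubes $I$ of side $e^{-t}$. Keep only the cube on which $\min_IZ_t$ is largest. By (5),
$$F(\gamma)-F(\gamma_t)\ge\gamma\,\mathbb E\max_I\min_IZ_t-td.$$
Let $H\to0$ and then $t\to\infty$, using (F2) and (6). At points of differentiability we get $\bar\tau'(\gamma)\ge\beta-d/\gamma=\tau'(\gamma)$. So $\bar\tau\ge\tau$.

For an upper bound choose $t$ with $\gamma_t=\beta$. By (4), $\gamma Z_t=\beta Y_t+H\int_0^t\gamma_sY_s\,ds$. Jensen's inequality, applied first conditionally on $\mathcal F_t$, gives
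$$F(\gamma)\le\frac{\beta^2}{4H}+td+H\int_0^t\gamma_s\,\mathbb E\max_QY_s\,ds=\frac{\tau(\gamma)+o(1)}H,$$
by (F2). This proves the claim.

By convexity, $HF'\to\tau'$ locally uniformly. Hence, whenever the parameter $\gamma$ converges to a finite limit that is at least $\beta$,
$$\delta_t=\frac{F(\gamma)-F(\gamma_t)+td}{\gamma_t}\to\beta t.\tag{20}$$

### Step 3. The tail for $\gamma\ge\beta$

Start from any sequence $H\to0$. By Helly's theorem, there is a subsequence along which
$$w_j(u)=\lim_{H\to0}e^{\beta u}p_{\tilde\gamma e^{-Hj}}(u)$$
exists for all $j\in\mathbb Z$ and $u\in\mathbb R$. Clearly $0\le w_j(u)\le e^{\beta u}$. Let $\mathsf P$ denote convolution with the standard Gaussian density. Lemma 4, (20) and exponential tilting give, for every $n$ and uniformly in $j$,
$$w_j(u)=(1+O(u^{-n}))\,\mathsf Pw_{j+1}(u)\qquad(u\ge C_n).\tag{21}$$
We show that this forces
$$w_j(u)=c_*u+O(1)\qquad(u\ge0),\tag{22}$$
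uniformly in $j$, for a single constant $c_*\ge0$.

*Polynomial growth.* Let $L$ be a large integer and $u\in[L,2L]$. Iterate (21), with $n=2$, for $L^2$ steps, keeping only Brownian paths that stay above $L/2$. The reflection principle gives
$$w_j(u)\ge\frac cL\int_{2L}^{4L}w_{j+L^2}.$$
So $I(L)=\sup_jL^{-1}\int_L^{2L}w_j$, which is finite, satisfies $I(2L)\le CI(L)$. Since $e^{-\beta u}w_j(u)$ is nonincreasing, $w_j(u)\le e^\beta\int_{u-1}^uw_j$. Hence $w_j(u)\le C(1+|u|)^l$ for some integer $l$.

Now (21), with $n=l+3$, shows that $e_j=w_j-\mathsf Pw_{j+1}$ satisfies $|e_j(u)|\le C(1+|u|)^{-3}$ on $\mathbb R$.

*Removing the error.* Write $f^{o}(u)=f(u)-f(-u)$, and let $\phi_t$ be the heat kernel. For $u,y>0$,
$$0\le\sum_{i\ge1}\big(\phi_i(u-y)-\phi_i(u+y)\big)\le2y+C.$$
Indeed, the corresponding integral over $t>0$ equals $2\min(u,y)$, and $t\mapsto\phi_t(x)$ has uniformly bounded variation on $[1,\infty)$. So the series $\sum_{i\ge0}\mathsf P^ie^o_{j+i}$ converges absolutely and is uniformly bounded. The odd functions
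$$f_j=w_j^o-\sum_{i\ge0}\mathsf P^ie^o_{j+i}$$
satisfy $f_j=\mathsf Pf_{j+1}$ and $|f_j(u)|\le C(1+|u|)^l$.

*A Liouville argument.* Differentiate $f_j=\mathsf P^if_{j+i}$ a total of $l+1$ times and let $i\to\infty$. This shows that the $f_j$ are polynomials. Their coefficients are bounded in $j$, and they have a common degree $r$ and a common leading coefficient. If $r\ge2$, the coefficient of $u^{r-2}$ changes by a fixed nonzero amount at each step, which is impossible. So $f_j(u)=c_*u$. This proves (22), and $c_*\ge0$ because $w_j\ge0$.

### Step 4. Conclusion

By (20) and (22), Lemma 5(b) applies to $V_{\tilde\gamma}$. The lower bound in Lemma 1 forces $c_*>0$. So $S_{\tilde\gamma}$ converges in law to $\beta^{-1}(\mathcal G+\log(c_*M'(Q)))$. These variables are centred and uniformly integrable, and hence
$$\log c_*=-\gamma_E-\mathbb E\log M'(Q).$$
Thus this constant $c_*$ does not depend on the subsequence, and (13) holds as $H\to0$.

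Set $a_H=e^{\tilde\gamma m_{\tilde\gamma}}(c_*e^{bd})^{\gamma/\beta}$. By Step 2, $H\log a_H\to\tau(\gamma)$. For continuous $f>0$, use (8) and (13) with
$$\varphi^H=-R^H-\tilde\gamma^{-1}\log\big(f\,(c_*e^{bd})^{-\gamma/\beta}\big).$$
Since $e^{\beta R}M'=e^{bd}\nu$, we obtain
$$\mathbb E\Big[\Xi\exp\Big(-a_H^{-1}\int_Qfe^{\gamma X^H}dx\Big)\Big]\to\mathbb E\Big[\Xi\exp\Big(-\int_Qf^{\beta/\gamma}d\nu\Big)\Big].$$
This proves part 2, including joint convergence with $X^H$.

For $\gamma\le\beta$ the limit measure is a measurable function of $X$. Under any coupling in which $X^H\to X$ in probability, joint convergence in law therefore implies convergence in probability. ∎
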